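\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hs}{\mathcal{H}}

\begin{document}

\begin{center}
{\LARGE\bf Area-minimizing Pairs of Unoriented Planes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent{\bf Abstract.}
The angle criterion of Lawlor and Nance decides when two oriented planes form an area-minimizing cone. The unoriented problem asks whether two planes are area-minimizing modulo $2$ exactly when their characterizing angles add up to at least $\pi$.

We prove this, in every dimension, for all pairs whose angles are at most $\pi/6$, and for all isoclinic pairs of dimension at least $\mathbf{6}$. The proof builds an area-nonincreasing retraction along Lawlor's necks and computes its Jacobian exactly.

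We also prove that isoclinic planes of dimension at least $6$ form an Almgren minimal set exactly when the angles add up to at least $2\pi/3$.

\tableofcontents

\section{Introduction}

The simplest singular cone is the union of two $m$-planes $P,Q$ through the origin. Knowing when it minimizes area tells us which self-intersections an area-minimizing surface can have. Up to congruence, the pair is described by its nonzero characterizing angles $\theta_1,\ldots,\theta_k\in(0,\pi/2]$.

For oriented planes, Morgan's angle conjecture was proved by Nance \cite{N} and Lawlor \cite{L89}. Nance constructed the calibrations. Lawlor constructed the competitors, from the special Lagrangian submanifolds now called Lawlor's necks. By their theorem, the pair minimizes for both relative orientations if and only if
\begin{equation}\label{angle}
\theta_1+\cdots+\theta_k\geq\pi .
\end{equation}
So \eqref{angle} is necessary for minimizing among unoriented surfaces, that is, modulo $2$. Whether it is sufficient is the \emph{unoriented angle problem}, which goes back to the work of Morgan and Lawlor \cite{M84,L89,L91}. A calibration says nothing about nonorientable competitors, so Nance's proof does not apply.

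Morgan \cite{M84} solved the case of $2$-planes, where \eqref{angle} means that the planes are orthogonal. In higher dimensions the main tool is Lawlor's Curvature Criterion \cite{L91}, which retracts an angular neighborhood of each plane onto that plane. It requires the \emph{smallest} angle to be at least twice the vanishing angle of a $k$-plane. That vanishing angle is larger than $\pi/(2k)$, so the criterion never reaches equality in \eqref{angle}. It also gives nothing when one angle is very small.

There is a parallel problem for soap films, modelled by Almgren minimal sets. Here the expected threshold for small angles is $2\pi/3$. See Morgan \cite{M93} for the conjecture and Lawlor \cite{L94} for its necessity part. Liang \cite{Li13,Li15} proved minimality for almost orthogonal planes. For recent work on singularities of minimizers modulo $2$, see Liu \cite{Liu}.

Our starting point is the treatment of cones over minimal products by Jiao, Cui and Xin \cite{JCX}. In high dimension the curvature of those cones is small compared with what Lawlor's retraction can tolerate. In the borderline cases, the exact Jacobian succeeds where the general estimate fails. We apply both observations to the $(k+1)$-dimensional cone swept out by Lawlor's necks. The resulting retraction preserves area on every neck, and this is what makes the bound sharp.

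\vspace{0.4cm}
\noindent{\bf Statement of Results.}
Throughout, $P\neq Q$ are planes of the same dimension through the origin of $\R^N$.

\begin{theorem}\label{A}
Suppose that $\theta_j\leq\pi/6$ for every $j$. Then $P\cup Q$ is area-minimizing modulo $2$ if and only if $\theta_1+\cdots+\theta_k\geq\pi$.
\end{theorem}

For arbitrary angles we obtain a sufficient condition.

\begin{theorem}\label{B}
If $\sum_j\min\{\theta_j,\pi/10\}\geq\pi$, then $P\cup Q$ is area-minimizing modulo $2$ and Almgren minimal.
\end{theorem}

The necks themselves also minimize among unoriented surfaces.

\begin{theorem}\label{C}
If $\sum_j\theta_j=\pi$ and all $\theta_j\leq\pi/6$, then Lawlor's neck in $\C^k$ with these angles is area-minimizing modulo $2$.
\end{theorem}

For isoclinic planes of dimension at least $6$, both problems have a complete answer.

\begin{theorem}\label{D}
Let $k\geq6$, $0<\theta\leq\pi/2$, $P=\R^k$ and $Q=e^{i\theta}\R^k$ in $\C^k$. Then
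\begin{enumerate}
\item[(1)] $P\cup Q$ is area-minimizing modulo $2$ if and only if $k\theta\geq\pi$;
\item[(2)] $P\cup Q$ is Almgren minimal if and only if $k\theta\geq2\pi/3$.
\end{enumerate}
\end{theorem}

\begin{remark}
As far as we know, the threshold in \eqref{angle} had previously been attained modulo $2$ only for orthogonal $2$-planes and their products with a Euclidean space. Theorem \ref{A} attains it on all of the simplex $\{\sum\theta_j=\pi\}$ except a proportion at most $k(5/6)^{k-1}$. We do not solve the unoriented angle problem for all pairs. The remaining cases are listed in Remark \ref{open}.
\end{remark}

The paper is arranged as follows.

Section 2 fixes the notation, states the retraction criterion, and describes the rotating frames given by Lawlor's necks.

Section 3 constructs the retraction, computes its Jacobian, and proves Theorems \ref{A}--\ref{C}.

Section 4 treats isoclinic planes and proves Theorem \ref{D}.

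\section{Preliminaries}

\subsection{Characterizing angles}

Let $m=\dim P=\dim Q$, $d=\dim(P\cap Q)$ and $k=m-d$. There are orthogonal coordinates $\R^N=\R^d\times\C^k\times\R^{N-d-2k}$ in which
\[
P=\R^d\times\R^k\times\{0\},\qquad
Q=\R^d\times(e^{i\theta_1}\R\times\cdots\times e^{i\theta_k}\R)\times\{0\},
\]
with $0<\theta_j\leq\pi/2$. The isometry $\sigma(z)_j=e^{i\theta_j}\bar z_j$ of $\C^k$, extended by the identity on the other factors, exchanges $P$ and $Q$.

Let $D_P,D_Q$ be the closed unit discs of the two planes, each of area $|D|$. The pair is \emph{area-minimizing modulo $2$} if $D_P+D_Q$ has the least mass among compactly supported rectifiable currents modulo $2$ with its boundary \cite[4.2.26]{F}. It is \emph{Almgren minimal} if
\[
\Hs^m(\chi(D_P\cup D_Q))\geq2|D|
\]
for every Lipschitz map $\chi$ that sends the closed unit ball into itself and is the identity outside the open unit ball. We call such a $\chi$ a deformation. By scaling, it is enough to test the unit ball.

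Let $\theta_k$ be the largest angle. The angle criterion \cite{N,L89} says that, for one of the two relative orientations, the pair minimizes among integral currents if and only if $\pi-\theta_k\leq\theta_1+\cdots+\theta_{k-1}$. If \eqref{angle} fails, there is therefore an integral competitor of smaller mass, and we can reduce it modulo $2$. This proves the ``only if'' parts of Theorem \ref{A} and Theorem \ref{D}(1).

\subsection{Area-nonincreasing retractions}

For a smooth map $f$ into $\R^k$, put $Jf=\sqrt{\det(Df\,Df^{T})}$. This is the norm of the form $f^*(dx_1\wedge\cdots\wedge dx_k)$, and it bounds the Jacobian of $f$ on every $k$-plane. The following is Lawlor's retraction argument \cite{L91}, in the form we need.

\begin{prop}\label{crit}
Let $f:\C^k\to\R^k$ be continuous, and let $\Omega=\{f\neq0\}$. Assume that
\begin{enumerate}
\item[(i)] $f$ is the identity on $\R^k$;
\item[(ii)] $f$ is locally Lipschitz on $\Omega$, and on $\Omega\setminus\R^k$ it is smooth with $Jf\leq1$;
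\item[(iii)] $\Omega\cap\sigma(\Omega)=\empty\var{}$.
\end{enumerate}
Then $P\cup Q$ is area-minimizing modulo $2$ and Almgren minimal.
\end{prop}

Here (iii) means that $\Omega$ and $\sigma(\Omega)$ are disjoint.

\begin{proof}
Put $\widehat\Omega=\R^d\times\Omega\times\R^{N-d-2k}$. For $\varepsilon>0$ define
\[
c_\varepsilon(\xi)=\max\{|\xi|-\varepsilon,0\}\frac{\xi}{|\xi|},\qquad
g_\varepsilon(v,z,v')=(v,c_\varepsilon(f(z)),0)\in P,
\]
with $c_\varepsilon(0)=0$. The map $c_\varepsilon$ is $1$-Lipschitz and vanishes near $0$. Hence $g_\varepsilon$ is locally Lipschitz on all of $\R^N$. It sends the complement of $\widehat\Omega$ into the null set $P\cap Q$. By (i) and (iii), that complement contains $Q$. By (i), (ii) and the area formula,
\begin{equation}\label{nonincr}
\Hs^m(g_\varepsilon(S))\leq\Hs^m(S\cap\widehat\Omega)
\end{equation}
for every countably $m$-rectifiable set $S$.

Let $T$ be a competitor modulo $2$. The currents $(g_\varepsilon)_\#T$ and $(g_\varepsilon)_\#(D_P+D_Q)$ are compactly supported in the $m$-plane $P$ and have the same boundary. So they are equal. The second is $g_\varepsilon(D_P)$ with multiplicity one, and its area tends to $|D|$ as $\varepsilon\to0$. By \eqref{nonincr}, $T$ has mass at least $|D|$ in $\widehat\Omega$. Applying $\sigma$, it also has mass at least $|D|$ in the disjoint set $\sigma(\widehat\Omega)$.

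Let $\chi$ be a deformation. The maps $g_\varepsilon\circ\chi$ and $g_\varepsilon$ agree on $\partial D_P$. By degree theory, $g_\varepsilon(\chi(D_P))$ contains almost all of $g_\varepsilon(D_P)$. Hence $\Hs^m(\chi(D_P)\cap\widehat\Omega)\geq|D|$. In the same way, $\Hs^m(\chi(D_Q)\cap\sigma(\widehat\Omega))\geq|D|$.
\end{proof}

\subsection{Lawlor's necks and their frames}

We write $s=\sin\beta$ and $c=\cos\beta$ for $\beta\in(0,\pi/2]$. In this subsection and in Section 3, a prime denotes $d/d\beta$.

Fix $\nu\geq1$ and $a_1,\ldots,a_k>0$. Define $t=t(\beta)\geq0$ and $\lambda_j=\lambda_j(\beta)$ by
\begin{equation}\label{lambda}
\prod_{j}(1+a_jt)=s^{-2\nu},\qquad
\lambda_j=\nu\,\frac{(a_j^{-1}+t)^{-1}}{\sum_i(a_i^{-1}+t)^{-1}} .
\end{equation}
Put
\[
\varphi_j(\beta)=\int_0^\beta\lambda_j,\qquad
\delta=\max_j\lambda_j,\qquad
\mu=\frac1\nu\sum_j\lambda_j^2 .
\]
Then $\sum\lambda_j=\nu$ and $\mu\leq\delta$, and $\lambda_j\to\nu/k$ as $\beta\to0$. Logarithmic differentiation of \eqref{lambda} gives
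\begin{equation}\label{ode}
\big(\log(a_j^{-1}+t)\big)'=-2\lambda_j\cot\beta,\qquad
\lambda_j'=2\lambda_j(\lambda_j-\mu)\cot\beta .
\end{equation}

Suppose that $\nu=1$ and $\theta_j=2\varphi_j(\pi/2)$. Put $r_j=(a_j^{-1}+t)^{1/2}$ and
\begin{equation}\label{neck}
L_+=\big\{(r_j(\beta)e^{i\varphi_j(\beta)}\omega_j)_{j=1}^k:\ 0<\beta\leq\pi/2,\ \omega\in S^{k-1}\big\}.
\end{equation}
Then $L=L_+\cup\sigma(L_+)$ is Lawlor's neck \cite{L89}, reparametrized by $\beta$. We shall also use $\nu>1$, for pairs above the threshold.

\begin{prop}\label{onto}
Let $\vartheta_1,\ldots,\vartheta_k>0$ have sum $\nu\pi$. Then the $a_j$ can be chosen so that $2\varphi_j(\pi/2)=\vartheta_j$ for every $j$.
\end{prop}

\begin{proof}
Write $(a_j^{-1}+t)^{-1}=a_j/(1+a_jt)$. Then \eqref{lambda} makes sense on the closed simplex $\{a_j\geq0,\ \sum a_j=1\}$. By dominated convergence, $a\mapsto\frac{2}{\nu\pi}(\varphi_j(\pi/2))_j$ is a continuous map of this simplex into itself. It carries each face into itself, so it has degree one and is onto. For the same reason, the preimages of an interior point are interior.
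\end{proof}

We now bound $\delta$ in terms of the angles. For a constant $\eta\geq0$ put
\begin{equation}\label{hgamma}
h=\tfrac16\cot\beta+\eta,\qquad
\gamma=s^2\big(-h'-2h^2-2\mu h\cot\beta\big).
\end{equation}
With $\ell=c/6+\eta s$, this reads $\gamma=\frac16-2\ell^2-2\mu c\ell$.

\begin{prop}\label{est}
Let $\vartheta_j=2\varphi_j(\pi/2)$. The inequality
\begin{equation}\label{key}
\gamma\geq2\delta^2\quad\text{on }(0,\pi/2]
\end{equation}
holds in each of the following cases:
\begin{enumerate}
\item[(a)] all $\vartheta_j\leq\pi/6$, and $\eta=0$;
\item[(b)] all $\vartheta_j\leq\pi/10$, and $\eta=1/8$. In this case also $\delta\leq1/8$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $a_1$ be the largest of the $a_j$, so that $\delta=\lambda_1$. Put $n=1/\delta$, $\rho_j=\lambda_j/\delta\in(0,1]$ and $e=1-\mu/\delta\in[0,1)$. Then
\[
n=\frac1\nu\sum\rho_j,\qquad ne=\frac1\nu\sum\rho_j(1-\rho_j),\qquad n'=-2e\cot\beta .
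\]
So $n$ is nonincreasing, and $n(\beta)\leq n(\pi/2)-2\log s$.

Let $\bar n$ be the mean of $n$ over $(0,\pi/2)$. The mean of $\delta$ is $\vartheta_1/\pi$, so Jensen's inequality gives $\bar n\geq\pi/\vartheta_1$. The mean of $-\log s$ is $\log2$. Hence
\begin{equation}\label{crude}
n(\beta)\geq n(\pi/2)\geq\bar n-2\log2>\frac{\pi}{\vartheta_1}-\frac75 .
\end{equation}

(b) By \eqref{crude}, $\mu\leq\delta\leq1/8$. Also $\ell\leq5/24$, and
\[
c\ell=\tfrac1{12}+\tfrac1{12}\cos2\beta+\tfrac1{16}\sin2\beta\leq\tfrac3{16}.
\]
Therefore
\[
\gamma\geq\frac16-\frac{25}{288}-\frac3{64}=\frac{19}{576}>\frac1{32}\geq2\delta^2 .
\]

(a) Now \eqref{key} is equivalent to
\begin{equation}\label{key2}
12\delta^2+2\mu c^2+\tfrac13c^2\leq1 .
\end{equation}
This is clear where $\delta\leq1/6$. Fix $\beta$ with $n=n(\beta)<6$. By \eqref{crude},
\[
6-n<\tfrac75,\qquad n>\tfrac92,\qquad \delta<\tfrac29 .
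\]

We need a second bound for $6-n$. For $\alpha<\beta$ put $R=(a_1^{-1}+t(\alpha))/(a_1^{-1}+t(\beta))\geq1$. Since $\lambda_1$ is nondecreasing, \eqref{ode} gives
\[
R\leq(\sin\beta/\sin\alpha)^{2\delta}\leq(\beta/\alpha)^{2\delta}.
\]
Here and below, quantities without an argument are evaluated at $\beta$. By \eqref{lambda},
\[
\rho_j(\alpha)=\frac{\rho_jR}{1+\rho_j(R-1)}\leq\rho_j+\rho_j(1-\rho_j)(R-1).
\]
Thus $n(\alpha)\leq n+ne\big((\beta/\alpha)^{2\delta}-1\big)$ for $\alpha<\beta$, while $n(\alpha)\leq n$ for $\alpha\geq\beta$. Taking the mean and using $\beta\leq\pi s/2$, we get
\begin{equation}\label{fine}
6-n\leq\bar n-n\leq\frac2\pi\cdot ne\cdot\frac{2\delta\beta}{1-2\delta}\leq\frac{18}5\,es .
\end{equation}

Subtract the left side of \eqref{key2} from $1$ and divide by $\delta$. Since $\mu=\delta(1-e)$, the result is
\[
2ec^2+\Big(2+\frac n3\Big)s^2-(6-n)\Big(2\delta+\frac23\Big)\ \geq\ 2ec^2+\frac72s^2-\frac{10}9(6-n).
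\]
If $s\geq2/3$, the right side is nonnegative because $\frac72s^2\geq\frac{14}9\geq\frac{10}9(6-n)$. If $s\leq2/3$, then by \eqref{fine} it is at least
\[
e\big(2c^2+\tfrac72s^2-4s\big)=\tfrac e2(2-3s)(2-s)\geq0 .\qedhere
\]
\end{proof}

\section{Pairs of planes with small angles}

Fix frames as in Section 2.3 and a function $h$ satisfying \eqref{key}. Put $\Lambda=\operatorname{diag}(\lambda_j)$. For $z\in\C^k$, define $x=x(\beta,z)$ and $y=y(\beta,z)$ in $\R^k$ by
\[
x_j+iy_j=e^{-i\varphi_j(\beta)}z_j .
\]
For fixed $\beta$ these are orthonormal coordinates. For fixed $z$ they satisfy $x'=\Lambda y$ and $y'=-\Lambda x$. Consider
\begin{equation}\label{F}
F(\beta,z)=\Lambda x\cdot y+h|y|^2,\qquad \Omega=\{z:\ F(\pi/2,z)<0\}.
\end{equation}
The quadrics $\{F(\beta,\cdot)=0\}$ will sweep out $\Omega\setminus\R^k$. On each of them the retraction will be a linear map.

We use the notation
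\[
u=\Lambda x,\quad v=\Lambda y,\quad A=|u|^2,\quad B=\frac{u\cdot v}{s},\quad C=\frac{|v|^2}{s^2},\quad G=\frac{\gamma|y|^2}{s^2}.
\]
The Cauchy--Schwarz inequality and \eqref{key} give
\begin{equation}\label{ABCG}
B^2\leq AC,\qquad G\geq2C .
\end{equation}

\begin{prop}\label{trans}
Suppose that $F(\beta,z)=0$ and $z\neq0$. Then, in the coordinates $(x,y)$,
\[
\nabla F=(v,\ u+2hy),\qquad |u+2hy|^2=A,
\]
and
\[
W:=-\partial_\beta F=A-2cB+G-s^2C\geq\tfrac13(A+C)>0 .
\]
\end{prop}

\begin{proof}
The formula for $\nabla F$ is immediate, and $|u+2hy|^2=A+4hF=A$.

By \eqref{ode}, $\Lambda'x\cdot y=2\cot\beta\,(u\cdot v-\mu\,u\cdot y)$. Since $u\cdot y=-h|y|^2$,
\begin{align*}
\partial_\beta F&=\Lambda'x\cdot y+|v|^2-|u|^2+h'|y|^2-2h\,u\cdot y\\
&=2cB+s^2C-A+\big(h'+2h^2+2\mu h\cot\beta\big)|y|^2\\
&=2cB+s^2C-A-G .
\end{align*}
By \eqref{ABCG},
\[
W\geq A-2c\sqrt{AC}+(1+c^2)C=(\sqrt A-c\sqrt C)^2+C .
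\]
Finally, $A\leq2(\sqrt A-c\sqrt C)^2+2C$, so $A+C\leq3W$.
\end{proof}

Thus, for $z\neq0$, the function $F(\cdot,z)$ has at most one zero, and it changes sign there from $+$ to $-$.

If $z\notin\R^k$, then $F(\beta,z)\to+\infty$ as $\beta\to0$. So each $z\in\Omega\setminus\R^k$ has exactly one zero $\beta(z)\in(0,\pi/2)$. By the implicit function theorem, $\beta(z)$ is smooth and $\nabla\beta=\nabla F/W$.

If $z\in\R^k\setminus\{0\}$, then
\[
F=\sum_jz_j^2\sin\varphi_j\,(h\sin\varphi_j-\lambda_j\cos\varphi_j).
\]
Each bracket tends to $-5\nu/(6k)$ as $\beta\to0$. So $F(\cdot,z)$ is negative for small $\beta$, and hence for all $\beta$. In particular $\R^k\setminus\{0\}\subset\Omega$.

Put
\[
q_j(\beta)=\exp\Big(-\int_0^\beta\lambda_j(\alpha)\tan\alpha\,d\alpha\Big).
\]
Then $0<q_j\leq1$ and $\prod q_j=c^\nu$, and $q_j\to0$ as $\beta\to\pi/2$. Define $f:\C^k\to\R^k$ by
\begin{equation}\label{f}
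f_j(z)=q_j(\beta(z))\,x_j(\beta(z),z)\quad\text{on }\Omega\setminus\R^k,
\end{equation}
by $f(z)=z$ on $\R^k$, and by $f=0$ outside $\Omega$. In \eqref{f} we have $x\neq0$, since otherwise $F=h|y|^2>0$. So $\Omega=\{f\neq0\}$.

\begin{prop}\label{jac}
The map $f$ is continuous and satisfies (i) and (ii) of Proposition \ref{crit}.
\end{prop}

\begin{proof}
\emph{Continuity.} Let $\beta_1\in(0,\pi/2)$. At a nonzero point of $\R^k$ we have $F(\beta_1,\cdot)<0$, so $\beta(z)<\beta_1$ nearby. At a nonzero point of $\partial\Omega$ we have $F(\beta_1,\cdot)>0$, so $\beta(z)>\beta_1$ nearby. Thus $\beta(z)$ tends to $0$ at the first kind of point, and to $\pi/2$ at the second. Together with $|f(z)|\leq|z|$, this proves continuity.

\emph{Lipschitz bound.} Let $dx_j,dy_j$ be the coframe at the frozen value $\beta=\beta(z)$. Then
\begin{equation}\label{df}
df_j=q_j\,(dx_j+w_j\,d\beta),\qquad w=v-u\tan\beta .
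\end{equation}
We have $|w|\leq\sqrt{A+C}/c$ and $|\nabla F|\leq\sqrt{A+C}$. By Proposition \ref{trans}, $\|Df\|\leq1+3/c$ on $\Omega\setminus\R^k$. This bound is locally uniform in $\Omega$, and $f$ is continuous across the subspace $\R^k$. So $f$ is locally Lipschitz on $\Omega$.

\emph{The Jacobian.} Write $\nabla\beta=(\beta_x,\beta_y)$. By \eqref{df}, $Df$ is $\operatorname{diag}(q_j)$ times the matrix $(I+w\beta_x^T\ \ \ w\beta_y^T)$. The matrix determinant lemma gives
\[
(Jf)^2=c^{2\nu}\big[(1+w\cdot\beta_x)^2+|w|^2|\beta_y|^2\big].
\]
By Proposition \ref{trans}, $\beta_x=v/W$ and $|\beta_y|^2=A/W^2$. Put
\[
E=W+s^2C=A-2cB+G .
\]
Then $c\,(W+w\cdot v)=cE-s^2B$ and $c^2|w|^2=s^2(A-2cB+c^2C)$. Hence $(Jf)^2=c^{2\nu-2}M/W^2$, where
\[
M=(cE-s^2B)^2+s^2A\,(A-2cB+c^2C).
\]
Since $\nu\geq1$, it suffices to show that $M\leq W^2=(E-s^2C)^2$. Expanding,
\[
\frac{W^2-M}{s^2}=E^2+2cEB-A^2+2cAB-2CE-c^2AC+s^2(C^2-B^2).
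\]
Now $E^2+2cEB=(A-cB+G)^2-c^2B^2=A^2+G^2+2AG-2cAB-2cBG$. Therefore
\begin{equation}\label{identity}
\frac{W^2-M}{s^2}=A\big(2G-(2+c^2)C\big)+(G-2cB)(G-2C)+s^2(C^2-B^2).
\end{equation}
Put $H=G-2C$, which is nonnegative by \eqref{ABCG}. Using $B^2\leq AC$, the right side of \eqref{identity} is at least
\[
A(2G-3C)+\big(G-2\sqrt{AC}\big)H=AC+H^2+2H\big(A+C-\sqrt{AC}\big)\geq0 .\qedhere
\]
\end{proof}

It remains to separate $\Omega$ from its mirror image.

\begin{prop}\label{disj}
Put $g_j=\theta_j-2\varphi_j(\pi/2)$. Suppose either that all $g_j=0$, or that all $g_j\in[0,\pi/2]$ and $\eta\geq\delta(\pi/2)$. Then $\Omega$ and $\sigma(\Omega)$ are disjoint.
\end{prop}

\begin{proof}
Write $z_j=|z_j|e^{i(\theta_j/2+\alpha_j)}$. The map $\sigma$ replaces $\alpha_j$ by $-\alpha_j$. At $\beta=\pi/2$ we have $h=\eta$ and $x_j+iy_j=|z_j|e^{i(\alpha_j+g_j/2)}$. Hence
\[
F(\pi/2,z)+F(\pi/2,\sigma z)=\sum_j|z_j|^2\big[\eta+(\lambda_j\sin g_j-\eta\cos g_j)\cos2\alpha_j\big].
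\]
In both cases $|\lambda_j\sin g_j-\eta\cos g_j|\leq\eta$. So the sum is nonnegative, and the two terms on the left cannot both be negative.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Necessity in Theorem \ref{A} was shown in Section 2.1. For sufficiency in Theorem \ref{A}, take $\vartheta_j=\theta_j$ and $\eta=0$. For Theorem \ref{B}, take $\vartheta_j=\min\{\theta_j,\pi/10\}$ and $\eta=1/8$.

In both cases $\nu=\frac1\pi\sum\vartheta_j\geq1$. Choose the frames by Proposition \ref{onto}. Proposition \ref{est} gives \eqref{key}, and in the second case also $\delta\leq\eta$. By Propositions \ref{jac} and \ref{disj}, the map \eqref{f} satisfies all the hypotheses of Proposition \ref{crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Take $\nu=1$ and $\eta=0$. At the point of \eqref{neck} with parameters $(\beta,\omega)$, $\beta<\pi/2$, we have $x_j=r_j\omega_j$ and $y=0$. So this point lies in $\Omega$ and $\beta(z)=\beta$. The rest of $L$, apart from the waist $\beta=\pi/2$, lies in $\sigma(\Omega)$.

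Each $q_jr_j$ decreases strictly from $\infty$ to $0$, so $f$ is injective on $L\cap\Omega$. There $B=C=G=0$, and \eqref{identity} gives $Jf=1$.

The products $\lambda_jr_j^2$ do not depend on $j$. So, by \eqref{ode}, the tangent plane of $L$ is spanned by the vectors $(\xi,0)$ with $\xi\perp u$, together with $(-cu,su)$. By \eqref{df}, this is the row space of $Df$. Hence $f$ preserves area on $L\cap\Omega$.

Let $S\subset L$ be a compact smooth domain, and let $\partial T=\partial S$ modulo $2$. As in Proposition \ref{crit}, $(g_\varepsilon)_\#T=(g_\varepsilon)_\#S$. The mass of this current tends to $\Hs^k(S\cap\Omega)$ as $\varepsilon\to0$. So $T$ has at least this much mass in $\Omega$. The same holds in $\sigma(\Omega)$, and adding the two inequalities proves the theorem.
\end{proof}

\section{Isoclinic pairs of dimension at least $6$}

Let $k\geq6$, $P=\R^k$ and $Q=e^{i\theta}\R^k$. The isoclinic necks all lie in the cone
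\[
K=\{w\omega:\ w\in\C,\ \omega\in S^{k-1}\},
\]
whose link is $(S^1\times S^{k-1})/\mathbb Z_2$. This is the variety of real $2\times k$ matrices of rank at most one, studied by Kerckhove and Lawlor \cite{KL}. We shall retract onto $K$ and then use directed slicing \cite{L98} to reduce to a planar problem.

For a line $l=[\omega]\in\R P^{k-1}$, put $K_l=\C\omega$ and give it the metric $|w|^{k-1}|dw|$. It is a flat cone of total angle $2\pi k$, with local isometric coordinate $\zeta=w^k/k$. Its polar coordinates are $\rho=|w|^k/k$ and $t=k\arg w$. We denote length in this metric by $\operatorname{len}$.

Every $z$ with $\sum z_j^2\neq0$ can be written as
\[
z=e^{i\psi}(X\omega+iZ\omega^*),\qquad X>Z\geq0,
\]
with $\omega,\omega^*\in\R^k$ orthonormal. The pair $(\psi,\omega)$ is determined up to $(\psi+\pi,-\omega)$. Locally, $\psi$, $\omega$, $X$ and $Z^2$ are smooth. Put
\[
\tau=Z/X,\qquad U=\{\tau<1/2\},\qquad p(\tau)=(1-2\tau^2)(1-4\tau^2).
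\]
Define $\mathcal R(z)=p(\tau)^{1/k}Xe^{i\psi}\omega$ on $U$, and $\mathcal R=0$ elsewhere. This is a continuous retraction of $\C^k$ onto $K$, and it is smooth on $U$. Locally on $U$, the $\zeta$-coordinate of $\mathcal R$ is $\zeta=pX^ke^{ik\psi}/k$.

\begin{prop}\label{iso}
For every real $\alpha$, the form $d\operatorname{Re}(e^{-i\alpha}\zeta)\wedge\omega^*\mathrm{vol}$ has norm at most $1$ on $U$. Here $\omega^*\mathrm{vol}$ denotes the pullback of the volume form of $S^{k-1}$ under $z\mapsto\omega$.
\end{prop}

\begin{proof}
By continuity we may assume $Z>0$. Complete the two vectors in the decomposition of $z$ to an orthonormal basis by $e_3,\ldots,e_k$. Let $\phi$ be the component of $d\omega$ along the second vector, and put $\phi_j=d\omega\cdot e_j$. Differentiating the decomposition shows that
\[
dX,\quad dZ,\quad X\,d\psi-Z\phi,\quad X\phi-Z\,d\psi,\quad X\phi_3,\ \ldots,\ X\phi_k
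\]
are orthonormal. Consequently
\[
|\phi|^2=\frac{X^2+Z^2}{(X^2-Z^2)^2},\qquad |d\psi\wedge\phi|=\frac1{X^2-Z^2}.
\]
The pulled-back volume form is $\pm\phi\wedge\phi_3\wedge\cdots\wedge\phi_k$. So the square of the norm in question is
\[
\frac{(1+\tau^2)\,S_k\cos^2(k\psi-\alpha)+p^2\sin^2(k\psi-\alpha)}{(1-\tau^2)^2},
\qquad
S_k=\Big(p-\frac{\tau p_\tau}{k}\Big)^2+\Big(\frac{p_\tau}{k}\Big)^2 .
\]
On $[0,1/2]$ we have $p\geq0$ and $p_\tau\leq0$. Hence
\[
p^2\leq S_k\leq S_6=1-4\tau^2+\tfrac{64}{9}\tau^6(1+\tau^2)\leq1-3\tau^2 .
\]
Since $(1+\tau^2)(1-3\tau^2)\leq(1-\tau^2)^2$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}(1)]
Necessity was shown in Section 2.1. Assume $k\theta\geq\pi$. Let $\Omega$ be the part of $U$ where $\psi$ can be chosen with $|\psi|<\pi/(2k)$. With this choice, put $f=(p\cos k\psi)^{1/k}X\omega$ on $\Omega$, and $f=0$ elsewhere.

The map $f$ is continuous, is smooth on $\Omega$, and is the identity on $\R^k$. It pulls back the volume form of $\R^k$ to the form in Proposition \ref{iso} with $\alpha=0$. So $Jf\leq1$. The map $\sigma$ replaces $\psi$ by $\theta-\psi$ modulo $\pi$. Since $\pi/k\leq\theta\leq\pi/2$, the sets $\Omega$ and $\sigma(\Omega)$ are disjoint. Now apply Proposition \ref{crit}.
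\end{proof}

For part (2), let $\chi$ be a deformation, and put
\[
S=\chi(D_P\cup D_Q),\qquad \Gamma_l=\mathcal R(S)\cap K_l .
\]
Apply the coarea formula \cite[3.2.22]{F} to the map $z\mapsto[\omega]$ on $S\cap U$. Let $\xi$ be the unit tangent vector of a fibre. Choose $\alpha$ with $\operatorname{Re}(e^{-i\alpha}d\zeta(\xi))=|d\zeta(\xi)|$. Proposition \ref{iso} shows that $|d\zeta(\xi)|$ times the coarea factor is at most $1$. Hence
\begin{equation}\label{coarea}
\Hs^k(S)\geq\int_{\R P^{k-1}}\operatorname{len}(\Gamma_l)\,dl .
\end{equation}

For $l=[\omega]$, the set $\Gamma_l$ contains the four points $\pm\omega$ and $\pm e^{i\theta}\omega$. We call them terminals.

\begin{prop}\label{conn}
Each terminal lies in a compact connected subset of $\Gamma_l$ that contains either $0$ or the opposite terminal.
\end{prop}

\begin{proof}
By symmetry, consider the terminal $\omega$. The map $g=\mathcal R\circ\chi:D_P\to K$ is the identity on $\partial D_P$. Put $Y=g^{-1}(K_l)$, so that $Y\cap\partial D_P=\{\pm\omega\}$. It suffices to show that the component of $Y$ through $\omega$ meets $\{-\omega\}\cup g^{-1}(0)$.

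Suppose not. Since $Y$ is compact, it has an open and closed subset $Y_1$ that contains $\omega$ and misses $\{-\omega\}\cup g^{-1}(0)$. Take a small neighborhood $O$ of $Y_1$ in $D_P$ with $\overline O\cap Y=Y_1$. On $\overline O$ the map $g$ does not vanish, and the real line it determines lies in an affine chart centered at $l$. The coordinate of this line is a continuous map $b:\overline O\to\R^{k-1}$ with $b^{-1}(0)=Y_1$.

Let $\kappa\geq0$ be continuous, supported in $O$, and equal to $1$ near $Y_1$. Extend $b/\kappa$ by $\infty$ where $\kappa=0$. This gives a continuous map $D_P\to\R^{k-1}\cup\{\infty\}=S^{k-1}$. Its restriction to $\partial D_P$ takes the value $0$ only at $\omega$, and is a local homeomorphism there. So the restriction has degree $\pm1$, which is impossible for a map that extends to the disc.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}(2)]
Assume $k\theta\geq2\pi/3$. We claim that $\operatorname{len}(\Gamma_l)\geq4/k$ for every $l$. By \eqref{coarea}, this gives $\Hs^k(S)\geq2|S^{k-1}|/k=2|D|$, as required.

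We may assume that $\Gamma_l$ has finite length, so its compact connected subsets are arcwise connected. The terminals have $\rho=1/k$ and $t=0$, $k\theta$, $k\pi$, $k\pi+k\theta$. The sector
\[
\Sigma=\{-\pi/2\leq t\leq k\theta+\pi/2\}
\]
contains the terminals $\omega$ and $e^{i\theta}\omega$. Its interior is disjoint from the interior of $-\Sigma$. So it is enough to find length $2/k$ in the interior of $\Sigma$.

By Proposition \ref{conn}, there are arcs $I_1,I_2\subset\Gamma_l$ from these two terminals to $\partial\Sigma$. We count the vertex as part of $\partial\Sigma$, and stop each arc at its first boundary point.

We use a paired calibration, in the sense of Lawlor and Morgan \cite{LM}. On $\Sigma$, put $G_1=\rho\cos t$ for $|t|\leq\pi/2$, and $G_2=\rho\cos(t-k\theta)$ for $|t-k\theta|\leq\pi/2$. Extend both by zero. They are $1$-Lipschitz and vanish on $\partial\Sigma$, and each equals $1/k$ at its own terminal. If their positivity sets meet, then $k\theta<\pi$, and on the overlap
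\[
|\nabla(G_1+G_2)|=2\cos(k\theta/2)\leq1 .
\]
So $G_1+G_2$ is also $1$-Lipschitz.

If $I_1$ and $I_2$ are disjoint, each has length at least $1/k$. Otherwise, let $J$ be the first point of $I_2$ on $I_1$. Consider the two parts of $I_1$, and the part of $I_2$ before $J$. Their total length is at least
\[
\Big(\frac1k-G_1(J)\Big)+\big(G_1(J)+G_2(J)\big)+\Big(\frac1k-G_2(J)\Big)=\frac2k .
\]
This proves the claim.

For necessity (compare \cite{L94}), assume $k\theta<2\pi/3$. The triangle in the $\zeta$-plane with vertices $0$, $1/k$, $e^{ik\theta}/k$ has all angles less than $2\pi/3$. So its Steiner tree has length less than $2/k$.

Let $w_1,w_2:[0,1]\to\C$ be Lipschitz paths along this tree, in the coordinate $w$, from $0$ to $1$ and from $0$ to $e^{i\theta}$. Put
\[
\chi(r\omega)=w_1(r)\omega,\qquad \chi(re^{i\theta}\omega)=w_2(r)\omega\qquad(0\leq r\leq1),
\]
and let $\chi$ be the identity outside the open unit ball. This map is Lipschitz. Kirszbraun's theorem, followed inside the ball by the projection onto the ball, extends it to a deformation. The area of $\chi(D_P\cup D_Q)$ is $|S^{k-1}|$ times the length of the tree, which is less than $2|D|$.
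\end{proof}

\begin{remark}\label{open}
The following questions are not settled here.

(1) Is \eqref{angle} sufficient modulo $2$ for every pair? Theorems \ref{A}, \ref{B} and \ref{D} leave out the non-isoclinic pairs that have an angle larger than $\pi/6$ and satisfy $\sum\min\{\theta_j,\pi/10\}<\pi$. They also say nothing new for $k=3,4,5$. The first test case is $\theta_1=\theta_2=\theta_3=\pi/3$.

(2) Is $2\pi/3$ the threshold for Almgren minimality when the angles are small but unequal? For angles at most $\pi/6$, the proof of Theorem \ref{A} shows that $\sum\theta_j\geq\pi$ is sufficient.
\end{remark}

\begin{thebibliography}{99}

\bibitem{F} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{JCX} X. Jiao, H. Cui and J. Xin, \emph{Area-minimizing cones over products of Grassmannian manifolds}, arXiv preprint, 2021.

\bibitem{KL} M. Kerckhove and G. Lawlor, \emph{A family of stratified area-minimizing cones}, Duke Math. J. 96 (1999).

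\bibitem{L89} G. Lawlor, \emph{The angle criterion}, Invent. Math. 95 (1989), 437--446.

\bibitem{L91} G. Lawlor, \emph{A sufficient criterion for a cone to be area-minimizing}, Mem. Amer. Math. Soc. 91 (1991), no. 446.

\bibitem{L94} G. Lawlor, \emph{Pairs of planes which are not size-minimizing}, Indiana Univ. Math. J. 43 (1994).

\bibitem{L98} G. Lawlor, \emph{Proving area minimization by directed slicing}, Indiana Univ. Math. J. 47 (1998).

\bibitem{LM} G. Lawlor and F. Morgan, \emph{Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms}, Pacific J. Math. 166 (1994).

\bibitem{Li13} X. Liang, \emph{Almgren-minimality of unions of two almost orthogonal planes in $\R^4$}, Proc. London Math. Soc. 106 (2013).

\bibitem{Li15} X. Liang, \emph{On the topological minimality of unions of planes of arbitrary dimension}, Int. Math. Res. Not. (2015).

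\bibitem{Liu} Z. Liu, \emph{Area-minimizing submanifolds are not generically smooth, except for geodesics, minimal surfaces, and minimal hypersurfaces}, arXiv:2607.24735.

\bibitem{M84} F. Morgan, \emph{Examples of unoriented area-minimizing surfaces}, Trans. Amer. Math. Soc. 283 (1984), 225--237.

\bibitem{M93} F. Morgan, \emph{Soap films and mathematics}, Proc. Sympos. Pure Math. 54, Part 1 (1993).

\bibitem{N} D. Nance, \emph{Sufficient conditions for a pair of $n$-planes to be area-minimizing}, Math. Ann. 279 (1987), 161--164.

\end{thebibliography}

\end{document}
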